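\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\mP}{\mathbb P}
\newcommand{\sF}{\mathscr F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bV}{\bar V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Kinetic SDEs in supercritical Gaussian fields]{Kinetic SDEs in supercritical Gaussian force fields: the sharp threshold}
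\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how rough a Gaussian force field $F$ can be for the kinetic SDE
$$\mathrm dX_t=V_t\dd t,\qquad \mathrm dV_t=F(X_t)\dd t+\sqrt2\dd W_t$$
in $\R^{2d}$, $d\ge3$, to exist as the limit of its regularizations. The field is isotropic and self-similar, with H\"older regularity just below $-s$. Well-posedness was known for $s<1/3$, the whole subcritical range of the kinetic scaling. We prove that the true threshold is $s=1/2$. For $s<1/2$ and almost every $F$, there is a unique global weak solution satisfying Krylov's estimate from every starting point with nonzero velocity, and the regularized solutions converge to it. For $s\ge1/2$ the regularized solutions are not tight, and after renormalizing the force they converge to a Landau diffusion. The Coulomb field of a white noise charge in $\R^3$ lies exactly on the threshold.
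\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $W$ be a standard Brownian motion in $\R^d$. We study Newton's equation with noise, $\ddot X_t=F(X_t)+\sqrt2\dot W_t$. For $Z=(X,V)$ it reads
\begin{equation}\label{sde}
\mathrm dX_t=V_t\dd t,\qquad \mathrm dV_t=F(X_t)\dd t+\sqrt2\dd W_t .
\end{equation}
The force $F$ is a sample of a centered Gaussian field, independent of $W$, with covariance $\int e^{i\xi\cdot(x-y)}S(\xi)\dd\xi$, where
\begin{equation}\label{spec}
S(\xi)=|\xi|^{-\gamma}\big(c_1\Pi_\xi+c_2(I-\Pi_\xi)\big),\qquad \gamma\in[0,d),\qquad s:=\frac{d-\gamma}2 .
\end{equation}
Here $\Pi_\xi=\xi\otimes\xi/|\xi|^2$, and $c_1,c_2\ge0$ are not both zero. The field is a gradient if $c_2=0$ and solenoidal if $c_1=0$. For $c_1=c_2$ it is the field of Chen, Hao and Zhang \cite[Example 5.3]{CHZ}. In law, $F(\lambda\,\cdot)=\lambda^{-s}F$, and $F$ is a distribution of local H\"older regularity $-s-\delta$ for every $\delta>0$.

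Since $F$ has no pointwise values, we regularize it. Fix a smooth radial probability density $\rho$ supported in the unit ball, and put $F_\eps=F*\rho_\eps$ with $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$. Almost surely all the $F_\eps$ are smooth and grow sublinearly. For fixed $F$, let $\mP_z^\eps$ be the law on $C(\R_+;\R^{2d})$ of the solution of \eqref{sde} with force $F_\eps$ and $Z_0=z$.

\begin{definition}[Weak solutions]\label{def}
Fix $F$ and $z=(x,v)$. A weak solution of \eqref{sde} from $z$ consists of a Brownian motion $W$ and a continuous adapted process $Z$ on a filtered probability space such that
$$X_t=x+\int_0^tV_r\dd r,\qquad V_t=v+\lim_{\eps\to0}\int_0^tF_\eps(X_r)\dd r+\sqrt2W_t,$$
where the limit is in probability, locally uniformly in $t$.
\end{definition}

In \cite{CHZ} the equation is solved for $s<1/3$. Beyond this value the drift is supercritical for the kinetic scaling, a case that is left open there. We find the exact range of $s$ in which the regularized dynamics has a limit.

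\subsection{Main results}

The Galilean group $\G$ is $\R^{1+2d}$, with points $\zeta=(t,x,v)$ and
\begin{gather*}
\zeta\circ\zeta'=(t+t',\,x+x'+t'v,\,v+v'),\\
\delta_\lambda\zeta=(\lambda^2t,\lambda^3x,\lambda v),\qquad|\zeta|=|t|^{1/2}+|x|^{1/3}+|v|.
\end{gather*}
Let $B_R=\{|\zeta|<R\}$ and $f_{\zeta,\lambda}(\eta)=f(\zeta\circ\delta_\lambda\eta)$. For $\alpha\in(-1,0)$ and a distribution $f$ on $\G$, set
\begin{equation}\label{norm}
\|f\|_\alpha=\sup\lambda^{-\alpha}|\langle f_{\zeta,\lambda},\varphi\rangle|,
\end{equation}
the supremum being over $\zeta\in\G$, $\lambda\in(0,1]$ and $\varphi\in C_c^\infty(B_1)$ with $\|\varphi\|_{C^{2d+3}}\le1$.

As in \cite{HZ,CHZ}, uniqueness is proved among solutions that satisfy a Krylov estimate. We say that $Z$ satisfies Krylov's estimate of order $\alpha$ up to a stopping time $\tau$ if, for every $T>0$, there is $C$ such that
\begin{equation}\label{kry}
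\Big\|\int_{r\wedge\tau}^{t\wedge\tau}f(w,Z_w)\dd w\Big\|_{L^2}\le C(t-r)^{1+\alpha/2}\|f\|_\alpha
\end{equation}
for $0\le r\le t\le T$ and $f\in C_c^\infty(\G)$. Let $\tau_k$ be the exit time of $Z$ from
$$U_k=\{(x,v):|x|<k^2,\ 1/k<|v|<k\}.$$
For $s<1/2$, a weak solution is called \emph{admissible} if, for some $\alpha\in(-1,-2s)$, it satisfies \eqref{kry} up to every $\tau_k$.

\begin{theorem}\label{main}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] Suppose $s<1/2$, that is, $\gamma>d-1$. For almost every $F$ the following holds for all $z=(x,v)$ with $v\ne0$. Equation \eqref{sde} has an admissible weak solution from $z$, its law $\mP_z$ is unique, and $\mP_z^\eps\to\mP_z$ weakly as $\eps\to0$. The family $(\mP_z)$ is strong Markov and does not depend on $\rho$. Under $\mP_z$ the velocity never vanishes.
\item[(ii)] Suppose $s\ge1/2$. Fix $z=(x,v)$ with $v\neq0$ and a sequence $\eps_i\to0$. For almost every $F$, the laws $\mP_z^{\eps_i}$ are not tight on $C([0,T];\R^{2d})$ for any $T>0$.
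\end{enumerate}
\end{theorem}

The second theorem shows what happens for $s\geq 1/2$. Consider
\begin{equation}\label{reg}
\mathrm dX_t=V_t\dd t,\qquad\mathrm dV_t=\theta F_\eps(X_t)\dd t+\sqrt{2\nu}\dd W_t,\qquad Z_0=(0,v),
\end{equation}
with $\theta>0$ and $\nu\ge0$. We regard $\hat\rho(\xi)=\int e^{-i\xi\cdot x}\rho(x)\dd x$ as a function of $|\xi|$ and define
\begin{align}
\Lambda_\eps&=\int_1^\infty r^{2s-2}\hat\rho(\eps r)^2\dd r,\nonumber\\
D(v)&=\frac\pi{|v|}\int_{\mathbb S^{d-1}\cap v^\perp}S(e)\dd e
=\frac{\pi|\mathbb S^{d-2}|}{|v|}\Big(c_2\Pi_v+\frac{c_1+(d-2)c_2}{d-1}(I-\Pi_v)\Big).\label{D}
\end{align}
Then $\Lambda_\eps\sim\log(1/\eps)$ if $s=1/2$, and $\Lambda_\eps\sim c\,\eps^{1-2s}$ if $s>1/2$. An \emph{annealed} law is a law under the joint distribution of $F$ and $W$.

\begin{theorem}\label{landau}
Let $d\ge3$, $s\ge1/2$ and $v\ne0$. Let $\eps\to0$, $\theta^2\Lambda_\eps\to1$ and $\nu\to\nu_0\in[0,\infty)$. Then the annealed law of $V$ in \eqref{reg} converges weakly on $C(\R_+;\R^d)$ to the law of the diffusion started at $v$ with generator
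$$\cL\varphi=\dv\big((\nu_0I+D)\nabla\varphi\big).$$
If instead $\theta=\nu=1$ and $1/2\le s<1$, then $(V_{t/\Lambda_\eps})_{t\ge0}$ converges in annealed law to this diffusion with $\nu_0=0$.
\end{theorem}

\begin{remark}
Let $d=3$ and let $F$ be $\nabla(-\Delta)^{-1}$ applied to a spatial white noise. Then $s=1/2$, $c_1=(2\pi)^{-3}$ and $c_2=0$. In this case $\Lambda_\eps$ is the Coulomb logarithm and $D(v)=(8\pi|v|)^{-1}(I-\Pi_v)$ is Landau's matrix.
\end{remark}

\begin{remark}
For $d=2$ our proofs give Theorem \ref{main}\,(ii) unchanged, and existence and uniqueness up to each $\tau_k$ when $s<1/2$. Two questions remain open for $1/3\le s<1/2$: starting from rest, and continuation through zero velocity when $d=2$. Part (ii) concerns the regularized dynamics. It does not exclude weak solutions obtained in some other way.
\end{remark}

The proof has three parts.
\begin{itemize}
\item We solve kinetic SDEs with a deterministic drift $b(t,x,v)$ that is a distribution in all variables, when $b$ and $\dv_vb$ have regularity $\alpha>-1$ in the norm \eqref{norm} (Theorem \ref{det}).
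\item We show that for $s<1/2$ the field $F$ has any regularity below $-2s$ in this norm, away from $v=0$ (Proposition \ref{regF}). In the anisotropic H\"older scale the corresponding exponent is $-3s$.
\item Near $v=0$, and for $s\ge1/2$, the force is not a perturbation of the noise. There we estimate the motion directly, one spatial scale at a time, with constants that do not deteriorate as $\nu\to0$.
\end{itemize}

\subsection{Background and motivation}

For kinetic SDEs with H\"older or Sobolev drifts we refer to \cite{CdR,Z18}. Distributional drifts have been studied in the spaces $L^q_t\mathbf C^\beta_{\boldsymbol a}$, where $x$ and $v$ carry the weights $\boldsymbol a=(3,1)$. The rescaled drift $\lambda\, b\circ\delta_\lambda$ has homogeneous norm proportional to $\lambda^{1+\beta-2/q}$, so the subcritical range is $\beta-2/q>-1$. For the field \eqref{spec}, $\beta$ must be below $-3s$.

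Issoglio, Pagliarani, Russo and Trevisani \cite{IPRT} treat $\beta>-1/2$, which corresponds to $s<1/6$. The paracontrolled theory of Hao, Zhang, Zhu and Zhu \cite{HZZZ} reaches $\beta>-2/3$, or $s<2/9$. Chen, Hao and Zhang \cite{CHZ} use a condition on $\dv_vb$ to cover all $\beta>-1$, or $s<1/3$. More recently, Chen and Ren \cite{CR} have treated divergence-free drifts in some supercritical Lebesgue spaces, and Jabir, Kinzebulatov and Yue \cite{JKY} critical drifts of Morrey type. To our knowledge no earlier result applies to \eqref{sde} with $s\ge1/3$.

The gain from $1/3$ to $1/2$ has a simple cause. In time $\lambda^2$ the noise spreads the position over a distance $\lambda^3$, but a moving particle travels the much longer distance $\lambda^2|v|$. The spaces $L^q_t\mathbf C_{\boldsymbol a}^\beta$ record only the first kind of averaging. The norm \eqref{norm} records both, and it is weaker: $\|f\|_{\beta-2/q}\lesssim\|f\|_{L^q_t\mathbf C^\beta_{\boldsymbol a}}$. Along a straight line, $F$ is a fractional Gaussian noise of Hurst index $1-s$ if $s<1/2$, and it has no restriction to lines if $s\geq1/2$.

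Several ideas come from earlier work. H\"older spaces of negative order on homogeneous groups are developed by Mayorcas and Singh \cite{MS}, and the need for them in kinetic problems is pointed out in \cite{IPRT}. Our Lemmas \ref{test} and \ref{schauder} are elementary cases of the reconstruction and Schauder estimates of \cite{Hai,MS}. The use of the divergence, of Krylov's estimate and of Young integration follows \cite{HZ,CHZ}. Colombo, Hess-Childs and Rowan \cite{CHR} use the motion of a particle across independent finite range scales to prove uniqueness for first order ODEs with random H\"older fields. They also remove a stagnation set by volume preservation, an idea that goes back to Aizenman \cite{Aiz}.

For smooth, rapidly mixing fields and $\nu=0$, the Landau limit is the theorem of Kesten and Papanicolaou \cite{KP}; see also \cite{DGL,KR}. From it we take the comparison with a straight line and the stopping before self-intersections. Long-range Lorentz gases are analyzed in \cite{NSV}, and Le Bihan \cite{LB} obtains the Coulomb logarithm for the fluctuations of particle systems with truncated potentials. In Theorem \ref{landau} there is no long-range cutoff, and for $s=1/2$ all scales between $\eps$ and $1$ contribute equally.

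\subsection{Structure of the paper}

Section \ref{s2} contains the product estimates and Section \ref{s3} the resolvent equation. Section \ref{s4} treats deterministic drifts. Theorem \ref{main}\,(i) is proved in Section \ref{s5}. Theorems \ref{landau} and \ref{main}\,(ii) are proved in Section \ref{s6}.

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. In Sections \ref{s2}--\ref{s4} the exponent $\alpha\in(-1,0)$ is fixed.

\section{Preliminaries}\label{s2}

\subsection{Galilean H\"older spaces}

The maps $\delta_\lambda$ are automorphisms of $\G$ with Jacobian $\lambda^Q$, where $Q=4d+2$. Lebesgue measure is invariant under translations and inversion. From the definition and H\"older's inequality,
\begin{equation}\label{basic}
\|f_{\zeta,\lambda}\|_\alpha\le\lambda^\alpha\|f\|_\alpha\quad(\lambda\le1),\qquad\|f\|_\alpha\lesssim\|f\|_{L^{Q/|\alpha|}(\G)}.
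\end{equation}
Put $[u]=\sup_{\zeta,\eta}|u(\zeta\circ\eta)-u(\zeta)|/|\eta|$, and let $\mathrm{Lip}$ be the Banach space of bounded $u$ with $[u]<\infty$. We have $[u_{\zeta,\lambda}]=\lambda[u]$ and $\|\nabla_vu\|_\infty\le[u]$. For $\varphi$ supported in a fixed ball, $\|\varphi\|_\infty\lesssim[\varphi]\lesssim\|\varphi\|_{C^1}$.

Fix $\varrho\in C_c^\infty(B_1)$ with integral one and set $\varrho^k_\zeta(\eta)=2^{kQ}\varrho(\delta_{2^k}(\zeta^{-1}\circ\eta))$. Then $\int\varrho_\zeta^k\dd\zeta\equiv1$.

\begin{lemma}\label{test}
If $f$ is locally bounded and $\varphi\in\mathrm{Lip}$ is supported in $B_R$, then
$|\langle f,\varphi\rangle|\le C_R\|f\|_\alpha[\varphi]$.
The same holds for any distribution $f$ if $\varphi$ is smooth.
\end{lemma}

\begin{proof}
Let $\varphi_k=\int\varphi(\zeta)\varrho^k_\zeta\dd\zeta$ for $k\ge0$, $\varphi_{-1}=0$ and $\psi_k=\varphi_k-\varphi_{k-1}$. The $\varphi_k$ are supported in a fixed ball and converge to $\varphi$ uniformly, and in $C^\infty$ if $\varphi$ is smooth. Since
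$$(\varphi_k)_{\zeta,2^{-k}}(\eta)-\varphi(\zeta)=\int\big(\varphi_{\zeta,2^{-k}}(\xi)-\varphi(\zeta)\big)\varrho(\xi^{-1}\circ\eta)\dd\xi,$$
the norm of $(\psi_k)_{\zeta,2^{-k}}$ in $C^{2d+3}(B_1)$ is at most $C2^{-k}[\varphi]$. Therefore
$$|\langle f,\psi_k\rangle|=\Big|\int\big\langle f_{\zeta,2^{-k}},\,\varrho\,(\psi_k)_{\zeta,2^{-k}}\big\rangle\dd\zeta\Big|\lesssim2^{-k(1+\alpha)}\|f\|_\alpha[\varphi],$$
because only a bounded set of $\zeta$ contributes. Now sum over $k$.
\end{proof}

\subsection{Product estimates}

Let $\cD^\alpha$ be the closure of $C_b^\infty(\G;\R^d)$, among distributions, in the norm
$$\|b\|_{\cD^\alpha}=\|b\|_\alpha+\|\dv_vb\|_\alpha.$$

\begin{lemma}\label{prod}
For $u\in\mathrm{Lip}$, $f\in L^\infty$ and $b\in C_b^\infty$,
$$\|fu\|_\alpha\lesssim\|f\|_\alpha(\|u\|_\infty+[u]),\qquad\|b\cdot\nabla_vu\|_\alpha\lesssim\|b\|_{\cD^\alpha}[u].$$
The first bound holds for any distribution $f$ if $u$ is also smooth.
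\end{lemma}

\begin{proof}
Let $\varphi$ be as in \eqref{norm}. For the first bound, apply Lemma \ref{test} and \eqref{basic} to $\langle f_{\zeta,\lambda},u_{\zeta,\lambda}\varphi\rangle$. For the second, put $w=(u_{\zeta,\lambda}-u(\zeta))/\lambda$. Then $w(0)=0$, $[w]=[u]$ and $\nabla_vw=(\nabla_vu)_{\zeta,\lambda}$. Integration by parts gives
$$\langle(b\cdot\nabla_vu)_{\zeta,\lambda},\varphi\rangle=-\langle b_{\zeta,\lambda},w\nabla_v\varphi\rangle-\lambda\langle(\dv_vb)_{\zeta,\lambda},w\varphi\rangle.$$
As $[w\nabla_v\varphi]+[w\varphi]\lesssim[u]$, Lemma \ref{test} bounds this by $C\lambda^\alpha\|b\|_{\cD^\alpha}[u]$.
\end{proof}

\section{PDEs with distributional drifts}\label{s3}

For $t>0$ let $\Gamma(t,\cdot)$ be the density of $(\sqrt2\int_0^tW_r\dd r,\sqrt2W_t)$, and let $\Gamma=0$ for $t\le0$. This Gaussian kernel is smooth on $\G\setminus\{0\}$, and $\Gamma\circ\delta_\lambda=\lambda^{2-Q}\Gamma$. For bounded $f$ and $\mu>0$, the function
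$$R_\mu f(\zeta)=\int f(\zeta\circ\eta)e^{-\mu t}\Gamma(\eta)\dd\eta,\qquad\eta=(t,x,v),$$
solves $(\mu-\partial_t-v\cdot\nabla_x-\Delta_v)u=f$ in distributions. Put $\|u\|_{(\mu)}=\sqrt\mu\|u\|_\infty+[u]$.

\begin{lemma}\label{schauder}
For $\mu\ge1$ and bounded $f$, we have $\|R_\mu f\|_{(\mu)}\lesssim\mu^{-(1+\alpha)/2}\|f\|_\alpha$.
\end{lemma}

\begin{proof}
With $\lambda=\mu^{-1/2}$ we have $(R_\mu f)_{0,\lambda}=\lambda^2R_1(f_{0,\lambda})$. By \eqref{basic} we may assume $\mu=1$ and $\|f\|_\alpha=1$. A dyadic partition of unity gives
$$e^{-t}\Gamma=\Gamma_\infty+\sum_{k\ge0}2^{k(Q-2)}\Gamma_k\circ\delta_{2^k},$$
where $(\Gamma_k)$ is bounded in $C_c^\infty(B_1)$ and $\Gamma_\infty$ is a Schwartz function. The $k$th term contributes $u_k(\zeta)=4^{-k}\langle f_{\zeta,2^{-k}},\Gamma_k\rangle$, so $|u_k|\lesssim2^{-k(2+\alpha)}$. If $|\eta|\le2^{-k}$ and $\eta'=\delta_{2^k}\eta$, Lemma \ref{test} gives
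$$|u_k(\zeta\circ\eta)-u_k(\zeta)|=4^{-k}\big|\langle f_{\zeta,2^{-k}},\Gamma_k(\eta'^{-1}\circ\cdot)-\Gamma_k\rangle\big|\lesssim2^{-k(1+\alpha)}|\eta|.$$
For $|\eta|>2^{-k}$ this follows from the bound on $|u_k|$. Both estimates are summable in $k$.

Finally, writing a Schwartz function $\varphi$ as $\int\varphi\varrho^0_\xi\dd\xi$ shows that $|\langle f_{\zeta,1},\varphi\rangle|$ is bounded by a Schwartz seminorm of $\varphi$. Apply this to $\Gamma_\infty$ and to $\Gamma_\infty(\eta^{-1}\circ\cdot)-\Gamma_\infty$ for $|\eta|\le1$.
\end{proof}

\begin{theorem}\label{pde}
For every $N$ there is $\mu_0\ge1$ with the following property. Let $\mu\ge\mu_0$ and $b,f\in C_b^\infty$ with $\|b\|_{\cD^\alpha}\le N$. Then
$$(\mu-\partial_t-v\cdot\nabla_x-\Delta_v-b\cdot\nabla_v)u=f$$
has a smooth solution $u=R^b_\mu f$, and for two such drifts $b,b'$,
\begin{equation}\label{res}
\|R^b_\mu f\|_{(\mu)}\lesssim\mu^{-\frac{1+\alpha}2}\|f\|_\alpha,\qquad\|R_\mu^bf-R_\mu^{b'}f\|_{(\mu)}\lesssim\|b-b'\|_{\cD^\alpha}\|f\|_\alpha.
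\end{equation}
\end{theorem}

\begin{proof}
By Lemmas \ref{prod} and \ref{schauder}, the operator $u\mapsto R_\mu(b\cdot\nabla_vu)$ has norm at most $1/2$ on $(\mathrm{Lip},\|\cdot\|_{(\mu)})$ once $\mu\geq\mu_0(N)$. So $u=R_\mu(f+b\cdot\nabla_vu)$ has a unique solution $R^b_\mu f$ for every bounded $f$, and it satisfies the first bound. The second follows from
$$R_\mu^bf-R_\mu^{b'}f=R^b_\mu\big((b-b')\cdot\nabla_vR_\mu^{b'}f\big).$$
For smooth $f$ the solution is smooth by H\"ormander's theorem \cite{Hor}.
\end{proof}

By \eqref{res}, $R_\mu^bf\in\mathrm{Lip}$ is defined by continuity for every $b\in\cD^\alpha$ and all large $\mu$.

\section{Solvability of SDEs with distributional drifts}\label{s4}

Let $b\in\cD^\alpha$, and let $b_n\in C_b^\infty$ converge to $b$ in $\cD^\alpha$. Let $Z^n$ solve
$$\mathrm dX^n_t=V^n_t\dd t,\qquad\mathrm dV_t^n=b_n(t,Z^n_t)\dd t+\sqrt2\dd W_t,\qquad Z_0^n=z=(x,v).$$
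We say that $(Z,W)$ solves the SDE with drift $b$ up to a stopping time $\tau$ if $W$ is a Brownian motion, $Z$ is continuous and adapted, and
$$X_{t\wedge\tau}=x+\int_0^{t\wedge\tau}V_r\dd r,\qquad V_{t\wedge\tau}=v+\lim_n\int_0^{t\wedge\tau}b_n(r,Z_r)\dd r+\sqrt2W_{t\wedge\tau},$$
with the limit understood as in Definition \ref{def}.

\begin{theorem}\label{det}
\begin{enumerate}
\item[(i)] The law of $Z^n$ converges to a law $\mP^b_z$ that does not depend on $(b_n)$. Under it, $(t,Z_t)$ is a strong Markov process.
\item[(ii)] Under $\mP_z^b$ the canonical process solves the SDE with drift $b$ for all times, and it satisfies \eqref{kry} up to every stopping time.
\item[(iii)] Let $U\ni z$ be bounded and open, with exit time $\tau$. Suppose that $(Z,W)$ solves the SDE with drift $b$ and satisfies \eqref{kry}, both up to $\tau$. Then $Z_{\cdot\wedge\tau}$ has the same law as under $\mP^b_z$.
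\end{enumerate}
\end{theorem}

\subsection{Krylov's estimate}

Write $\zeta^n_t=(t,Z^n_t)$. For $f\in C_b^\infty$ and $u_n=R^{b_n}_\mu f$, It\^o's formula gives
\begin{equation}\label{ito}
\int_r^tf(\zeta^n_w)\dd w=u_n(\zeta^n_r)-u_n(\zeta^n_t)+\mu\int_r^tu_n(\zeta^n_w)\dd w+\sqrt2\int_r^t\nabla_vu_n(\zeta^n_w)\cdot\mathrm dW_w.
\end{equation}
If $t-r\le1/\mu_0$, take $\mu=1/(t-r)$ and use \eqref{res}. Longer intervals can be subdivided. We obtain, uniformly in $n$ and in the starting point,
\begin{equation}\label{kryn}
\Big\|\int_r^tf(\zeta^n_w)\dd w\Big\|_2\le C_T(t-r)^{1+\alpha/2}\|f\|_\alpha,\qquad 0\le t-r\le T.
\end{equation}

\subsection{Existence and convergence}

\begin{proof}[Proof of Theorem \ref{det}\,(i) and (ii)]
Since $2+\alpha>1$, estimate \eqref{kryn} with $f=b_n$ and Kolmogorov's criterion show that $(Z^n,W)$ is tight. Let $(Z,W)$ be a limit point and $\zeta_t=(t,Z_t)$. By \eqref{ito} and \eqref{res}, $\zeta$ solves the martingale problem for
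$$\mathcal A=\big\{(R^b_\mu f,\ \mu R_\mu^bf-f):f\in C_b^\infty,\ \mu\ge\mu_0\big\}\subset C_b(\G)\times C_b(\G).$$
The same construction gives a solution for every initial law on $\G$. Every solution satisfies
$$\int_0^\infty e^{-\mu t}\,\E f(\zeta_t)\dd t=\E R_\mu^bf(\zeta_0),\qquad\mu\ge\mu_0,$$
which determines its one-dimensional marginals. By \cite[Theorem 4.4.2]{EK}, the martingale problem is well-posed and its solutions are strong Markov. Their laws are measurable in the starting point, being limits of measurable families. This proves (i).

By Fatou's lemma, \eqref{kryn} holds for $\zeta$. Hence $\int_0^\cdot b_m(\zeta_r)\dd r$ converges in $L^2(\Omega;C[0,T])$, by Kolmogorov's criterion. Apply \eqref{kryn} to $b_n-b_m$ and let $n\to\infty$ to get
$$\Big\|V_t-v-\sqrt2W_t-\int_0^tb_m(\zeta_r)\dd r\Big\|_2\lesssim\|b-b_m\|_\alpha.$$
So $(Z,W)$ solves the SDE, and $W$ is adapted to the completed filtration of $Z$.

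It remains to insert a stopping time $\tau$ in Krylov's estimate. Let $\mu=1/(t-r)\ge\mu_0$ and $u=R_\mu^bf$, and let $M$ be the martingale $u(\zeta_\cdot)-\int_0^\cdot(\mu u-f)(\zeta_w)\dd w$. By \eqref{res} and the unstopped estimate,
$$\|M_{t\wedge\tau}-M_{r\wedge\tau}\|_2\le\|M_t-M_r\|_2\lesssim(t-r)^{1+\alpha/2}\|f\|_\alpha.$$
Together with the bound on $\|u\|_\infty$, this gives \eqref{kry}.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{det}\,(iii)]
Work on $[0,T]$ and put
\begin{gather*}
\zeta_t=(t\wedge\tau,Z_{t\wedge\tau}),\qquad A^n_t=\int_0^{t\wedge\tau}b_n(\zeta_r)\dd r,\\
\eta^n_t=\big(t\wedge\tau,\ X_{t\wedge\tau},\ v+A_t^n+\sqrt2W_{t\wedge\tau}\big).
\end{gather*}
By a cutoff and Lemma \ref{prod}, estimate \eqref{kry} applies to all bounded smooth $f$. So $A^n$ converges in $C^{1+\alpha/2}([0,T];L^2)$.

Let $\varphi\in C_c^\infty(\G)$ and $g^n=\nabla_v\varphi(\eta^n)-\nabla_v\varphi(\zeta)$. This sequence is bounded in $C^{1/2}([0,T];L^2)$ and tends to zero in $C([0,T];L^2)$. It therefore tends to zero in $C^\beta([0,T];L^2)$ for $\beta\in(-\alpha/2,1/2)$. Young's inequality for the product $L^2\times L^2\to L^1$ gives $\int_0^tg^n\cdot\mathrm dA^n\to0$ in $L^1$. Apply It\^o's formula to $\varphi(\eta^n)$ and let $n\to\infty$. We find that
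$$\varphi(\zeta_t)-\int_0^{t\wedge\tau}(\partial_t+v\cdot\nabla_x+\Delta_v)\varphi(\zeta_r)\dd r-\lim_n\int_0^{t\wedge\tau}(b_n\cdot\nabla_v\varphi)(\zeta_r)\dd r$$
is a martingale. Take $\varphi$ equal to $u_m=R_\mu^{b_m}f$ near $[0,T]\times\overline U$. Then
$$u_m(\zeta_t)-\int_0^{t\wedge\tau}(\mu u_m-f)(\zeta_r)\dd r$$
differs from a martingale by $\lim_n\int_0^{t\wedge\tau}((b_n-b_m)\cdot\nabla_vu_m)(\zeta_r)\dd r$. By \eqref{kry} and Lemma \ref{prod}, this has $L^2$ norm at most $C\|b-b_m\|_{\cD^\alpha}[u_m]$, which tends to zero.

Thus $\zeta$ solves the martingale problem for $\mathcal A$ stopped on leaving $\R\times U$. If the martingale problem for an operator in $C_b\times C_b$ on a Polish space is well-posed, so is the problem stopped on leaving any open set \cite[Theorem 4.6.1]{EK}. This proves (iii).
\end{proof}

\section{Applications to Gaussian fields}\label{s5}

From now on $\bP$ and $\E$ refer to the joint law of the field and the Brownian motion.

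\subsection{Regularity away from zero velocity}

\begin{proposition}\label{regF}
Let $s<1/2$ and $\chi\in C_c^\infty(\R^d\times(\R^d\setminus\{0\}))$. Almost surely, for every $\alpha\in(-1,-2s)$, the drift $\chi(x,v)F(x)$ belongs to $\cD^\alpha$ and $\chi F_\eps\to\chi F$ in $\cD^\alpha$.
\end{proposition}

\begin{proof}
Put $f=\chi F$. As $f$ does not depend on time, it is enough to take $\zeta=(0,x,v)$ in \eqref{norm}. Let $\varphi$ be smooth and supported in a fixed ball $B_R$. Then $\langle f_{\zeta,\lambda},\varphi\rangle$ vanishes unless $(x,v)$ lies in a fixed bounded set. For small $\lambda$ it also vanishes unless $|v|\ge c>0$.

Since $F_{\zeta,\lambda}(t',x',v')=F(x+\lambda^2t'v+\lambda^3x')$, the variance involves the Fourier transform of $\chi_{\zeta,\lambda}\varphi$ at $(\lambda^2v\cdot\xi,\lambda^3\xi,0)$. Hence
\begin{equation}\label{var}
\E|\langle f_{\zeta,\lambda},\varphi\rangle|^2\lesssim\|\varphi\|_{C^1}^2\int\frac{|\xi|^{-\gamma}\dd\xi}{(1+\lambda^2|v\cdot\xi|+\lambda^3|\xi|)^2}\lesssim\lambda^{-4s}\|\varphi\|_{C^1}^2.
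\end{equation}
The last bound is clear for $\lambda$ away from zero. For small $\lambda$, drop $\lambda^3|\xi|$ and integrate first over $v^\perp$, which is possible because $\gamma>d-1$. What remains is a multiple of
$$\int_\R\frac{|r|^{2s-1}\dd r}{(1+\lambda^2|v||r|)^2}=C(\lambda^2|v|)^{-2s}.$$

Next we take suprema. Let $\lambda'\in[\lambda/2,\lambda]$, let $|\zeta^{-1}\circ\zeta'|\le\lambda$, and let $\varphi$ be as in \eqref{norm}. Then $\langle f_{\zeta',\lambda'},\varphi\rangle=\langle f_{\zeta,\lambda},\varphi'\rangle$, where $\varphi'$ is bounded in $C^{2d+3}$ and supported in a fixed ball. Expand $\varphi'$ in a Fourier series on a larger cube, and let $\varphi_k$ be the $k$th exponential times a fixed cutoff. All these pairings are bounded by a multiple of
$$Y_{\zeta,\lambda}=\sum_{k\in\mathbb Z^{2d+1}}(1+|k|)^{-2d-3}|\langle f_{\zeta,\lambda},\varphi_k\rangle|.$$
By \eqref{var} and Gaussianity, $\|Y_{\zeta,\lambda}\|_p\lesssim\lambda^{-2s}$ for every $p<\infty$. For each dyadic $\lambda$ we need $O(\lambda^{-4d})$ centers $\zeta$. So the $L^p$ norm of $\|f\|_\beta$ is at most $C\sum_{\lambda}\lambda^{-\beta-2s-4d/p}$. This is finite for $\beta<-2s$ and large $p$.

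Finally let $\alpha<\beta<-2s$ and $g=\chi'F$, where $\chi'$ is a cutoff of the same type, equal to one near the support of $\chi$. Let $g^y$ be the translate of $g$ by $y$ in the variable $x$. By Lemma \ref{test},
$$|\langle(g^y-g)_{\zeta,\lambda},\varphi\rangle|\lesssim\lambda^\beta\min(1,|y|\lambda^{-3})\|g\|_\beta\le\lambda^\alpha|y|^{(\beta-\alpha)/3}\|g\|_\beta.$$
Averaging against $\rho_\eps$ and using Lemma \ref{prod} gives $\|\chi F_\eps-\chi F\|_\alpha\to0$. The same argument applies to $\dv_v(\chi F)=\nabla_v\chi\cdot F$.
\end{proof}

\subsection{Estimates for one scale of the field}\label{layers}

In this subsection $s>0$ is arbitrary, $Z$ solves \eqref{reg}, and $\eps\le1/4$. Fix $K$ with $1/K<|v|<K$. Constants may depend on $K$ and on moment exponents, but not on $\eps,\theta,\nu$ or the scale $j$.

We use a finite range decomposition of a standard kind (cf.\ \cite{BGM,CHR}). Let $\ell_j=2^{-j}$ and define $n$ by $\ell_{n+1}<\eps\le\ell_n$. Choose a real radial $\phi\in C_c^\infty(\{|x|<1/2\})$ normalized so that
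$$|\xi|^{-\gamma-2}=\int_0^\infty\ell^{\gamma+1}\hat\phi(\ell|\xi|)^2\dd\ell.$$
Let $I_0=(1/2,\infty)$, $I_j=(\ell_{j+1},\ell_j]$ for $1\le j<n$, and $I_n=(0,\ell_n]$. We realize $\theta F_\eps$ as a sum $\sum_{j=0}^nG_j$ of independent centered Gaussian fields with spectral densities
$$S_j(\xi)=\theta^2\hat\rho(\eps|\xi|)^2\,|\xi|^{\gamma+2}S(\xi)\int_{I_j}\ell^{\gamma+1}\hat\phi(\ell|\xi|)^2\dd\ell.$$
The matrix $|\xi|^{\gamma+2}S(\xi)$ is a polynomial. So for $j\ge1$ the covariance $C_j(x)=\E[G_j(x)\otimes G_j(0)]$ vanishes for $|x|\ge3\ell_j$. Put
$$a_j=\theta\ell_j^{1/2-s},\qquad m_j=a_j\sqrt{1+j},\qquad M_j=\max_{0\le k\le2}\ \ell_j^{k+1/2}\sup_{|x|\le K^2}|\nabla^kG_j(x)|.$$
Integrating $|\xi|^{2k}S_j$ gives $\E|\nabla^kG_j(0)|^2\le C_ka_j^2\ell_j^{-1-2k}$ for all $k$. Sobolev embedding on cubes of side $\ell_j$, Gaussian concentration and a union bound then give
$$\|M_j\|_p\lesssim m_j\qquad(p<\infty).$$

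We stop the particle before it comes near its own past. Define
$$\underline V_t=\min_{0\le u\le t}\Big|\int_0^1V_{u+\lambda(t-u)}\dd\lambda\Big|,\qquad\sigma=\sigma_K(V)=K\wedge\inf\{t:|V_t|\ge K\text{ or }\underline V_t\le1/K\}.$$
The functional $\sigma_K$ is lower semicontinuous on path space. For $u\le t\le\sigma$,
\begin{equation}\label{chord}
1/K\le|V_t|\le K,\qquad|X_t|\le K^2,\qquad|X_t-X_u|\ge(t-u)/K.
\end{equation}
Write $\bV_t=V_{t\wedge\sigma}$. Let $\sF_u$ be generated by $(Z_r)_{r\le u}$. Let $\sF_u^j$ be generated by $\sF_u$, the whole path $W$, and the whole fields $G_i$ with $i\ne j$.

\begin{lemma}\label{fresh}
Let $j\ge1$ and let $y,y'$ be bounded $\sF_u$-measurable points. On the event $\{\dist(y,X[0,u])>4\ell_j\}$, for $k=0,1$,
$$\E[\nabla^kG_j(y)\mid\sF_u^j]=0,\qquad\E[\nabla^kG_j(y)\otimes G_j(y')\mid\sF^j_u]=\nabla^kC_j(y-y').$$
\end{lemma}

\begin{proof}
Take a grid of closed cubes of diameter $\ell_j/4$, and let $A$ be the union of those that meet $X[0,u]$. Fix one of its countably many values $A_0$, and let $A_0'$ be the open $\ell_j/4$-neighborhood of $A_0$. Let $\mathscr H$ be generated by $W$, the $G_i$ with $i\neq j$, and $G_j|_{A_0'}$.

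The solution stopped when $X$ leaves $A_0'$ is $\mathscr H$-measurable. So $\{A=A_0\}\in\mathscr H$, and the trace of $\sF^j_u$ on this event lies in $\mathscr H$. On its intersection with the event in the statement, $\dist(y,A_0')>3\ell_j$.

For a deterministic point $y$ with this property, $\nabla^kG_j(y)$ is independent of $\mathscr H$. By Gaussianity the same is true of the pair formed by it and $G_j(y')-\E[G_j(y')\mid\mathscr H]$. This proves both identities given $\mathscr H$ for deterministic points. By continuity we may substitute $\mathscr H$-measurable points. Summing over $A_0$ completes the proof.
\end{proof}

Let $t_j=5K\ell_j$. For $t_j\le t\le K$, which forces $j\ge1$, we use the notation
\begin{gather*}
u=t-t_j,\qquad y_r=X_u+(r-u)V_u,\qquad\cE=\{u<\sigma,\ \dist(y_t,X[0,u])>4\ell_j\}\in\sF_u,\\
O_j(t)=|\bV_t-\bV_u|+\frac1{t_j}\int_u^t|\bV_r-\bV_u|\dd r,\qquad N_j(t)=\one_{\{u<\sigma\le t\}}.
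\end{gather*}
Note that $\int N_j(t)\dd t\le t_j$, and that $|y_r|\le K^2$ for $r\in[u,t]$ on $\{u<\sigma\}$. On $\{t<\sigma\}$ we have
\begin{equation}\label{line}
\sup_{u\le r\le t}|X_r-y_r|\le t_jO_j(t),\qquad\one_{\cE^c}\le5K\,O_j(t).
\end{equation}
Indeed, $\dist(X_t,X[0,u])\ge5\ell_j$ by \eqref{chord}, so $\cE$ can fail only if $|X_t-y_t|\ge\ell_j$.

\begin{lemma}\label{first}
Let $t_j\le t\le K$. Let $\psi:\R^d\to\R^d$ be an $\sF^j_u$-measurable continuous random function with $\sup_{|w|\le K}|\psi(w)|\in L^2$. Then
\begin{multline*}
\big|\E[\one_{\{t<\sigma\}}G_j(X_t)\cdot\psi(V_t)]\big|\\
\lesssim\ell_j^{-1/2}\,\E\Big[M_j\Big((O_j(t)+N_j(t))|\psi(\bV_u)|+|\psi(\bV_t)-\psi(\bV_u)|\Big)\Big].
\end{multline*}
\end{lemma}

\begin{proof}
Subtract $\one_\cE G_j(y_t)\cdot\psi(V_u)$, which has mean zero by Lemma \ref{fresh}. On $\{t<\sigma\}$, \eqref{line} gives $|G_j(X_t)-\one_\cE G_j(y_t)|\lesssim\ell_j^{-1/2}M_jO_j(t)$. On $\{t\ge\sigma\}$ the subtracted term vanishes unless $N_j(t)=1$.
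\end{proof}

\begin{lemma}\label{moment}
For $p\ge4$, $r\ge0$ and $h>0$,
$$\Big\|\sup_{r\le t\le r+h}|\bV_t-\bV_r|\Big\|_p\lesssim\Big(\sqrt\nu+\sum_{j=0}^nm_j\Big)\sqrt h.$$
\end{lemma}

\begin{proof}
Let $H=\sup_{r<t}\|\bV_t-\bV_r\|_p/\sqrt{t-r}$, which is finite for fixed $\eps$. Let $Y$ be the supremum in the statement. Then $Y\le2K$, and $\|Y\|_p\lesssim H\sqrt h$ by Kolmogorov's criterion. Also $\|O_j(t)\|_p\lesssim H\ell_j^{1/2}$. With $\psi=\nabla|\cdot-\bV_r|^p$, It\^o's formula gives
$$\E|\bV_{r+h}-\bV_r|^p\le C\nu h\,\E Y^{p-2}+\sum_j\int_r^{r+h}\E[\one_{\{t<\sigma\}}G_j(X_t)\cdot\psi(V_t)]\dd t.$$
For $t\le r+t_j$ use $|G_j|\le\ell_j^{-1/2}M_j$. For larger $t$ use Lemma \ref{first}. The times with $t\le r+t_j$ or $N_j(t)=1$ have measure at most $(2t_j)\wedge h\lesssim\sqrt{\ell_jh}$. So the $j$th integral is bounded by a multiple of
$$\sqrt h\,\E[M_jY^{p-1}]+\ell_j^{-1/2}h\sup_t\E[M_jO_j(t)Y^{p-2}]\lesssim m_jH^{p-1}h^{p/2}.$$
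Hence $H^p\lesssim\nu H^{p-2}+H^{p-1}\sum_jm_j$, which gives the claim.
\end{proof}

\subsection{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{main}\,(i)]
Choose cutoffs $\chi_k$ as in Proposition \ref{regF}, equal to one near $\overline U_k$. Almost surely, Theorem \ref{det} applies to each drift $\chi_kF$. It gives laws $\mP_z^{(k)}$, which are the limits of the laws with drift $\chi_kF_\eps$ and depend on neither $\alpha$ nor $\rho$. By Theorem \ref{det}\,(iii), $\mP^{(k)}_z$ and $\mP_z^{(k+1)}$ agree up to $\tau_k$. So for $T\ge1$ the decreasing limit
$$q_T(z)=\lim_{k\to\infty}\mP_z^{(k)}(\tau_k\le T)$$
exists. We show that it vanishes whenever $v\neq 0$.

\emph{Step 1: an exit estimate.} Let $v\ne0$, $h>0$ and $\eps\le h|v|/4$. We claim that
\begin{equation}\label{exit}
\E\,\mP^\eps_{(0,v)}\Big(\sup_{t\le h}|V_t-v|\ge\frac{|v|}2\Big)\lesssim\Big(\frac{\sqrt h}{|v|}+\frac{h^{1-s}}{|v|^{1+s}}\Big)^{2d}.
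\end{equation}
By self-similarity, $(X_{ht}/(h|v|),V_{ht}/|v|)$ has the annealed law of the solution of \eqref{reg} with unit initial speed, regularization $\eps/(h|v|)$, $\theta=h^{1-s}|v|^{-1-s}$ and $\nu=h|v|^{-2}$. Take $K=3$. On $[0,1]$ the time $\sigma$ does not occur before the rescaled velocity has moved by $1/2$. Since $s<1/2$, we have $\sum_jm_j\lesssim\theta$. Now \eqref{exit} follows from Lemma \ref{moment} with $p=2d$ and Markov's inequality.

\emph{Step 2: stationarity.} For fixed $F$ and $W$, the regularized equation becomes a complete ODE with a divergence-free vector field in the variables $(X,V-\sqrt2W)$. So its flow preserves Lebesgue measure. For measurable $\Phi\ge0$ and the solution started at $(0,v)$, it follows that
\begin{equation}\label{inv}
\int\E\,\Phi(F(X_t+\cdot),V_t)\dd v=\int\E\,\Phi(F,v)\dd v.
\end{equation}
To see this, take a probability density $g$ and apply volume preservation to the function $g(x)\Phi(F(x+\cdot),v)$. Take expectations, move the starting position to the origin by stationarity of $F$, and integrate out $x$.

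\emph{Step 3: almost every starting point.} Put
$$\kappa=\max\Big(2,\frac{1+s}{1-s}\Big)<3\le d,\qquad h=k^{-\kappa}.$$
Let $h(w)=h$ if $|w|<k/3$ and $h(w)=T$ otherwise. Call a time $t$ \emph{bad} if
$$|V_t|\le2/k\qquad\text{or}\qquad\sup_{r\le h(V_t)}|V_{t+r}-V_t|\ge|V_t|/2.$$
Suppose that $|V_0|<k/3$ and that no multiple of $h$ in $[0,T]$ is bad. Then $|V|>1/k$ on $[0,T]$. Moreover, $|V|<k/2$ up to and including the first multiple of $h$ at which $|V|\ge k/3$, and $|V|<3k/4$ from then until time $T$. Thus $\tau_k>T$, provided $k$ is large in terms of $x$ and $T$.

Let $\Phi(F,v)$ be the $\mP^\eps_{(0,v)}$-probability that time $0$ is bad. For $\eps\le h/(2k)$, the Markov property, \eqref{inv} and \eqref{exit} give
\begin{align*}
&\int_{|v|<k/3}\E\,\mP^\eps_{(x,v)}(\tau_k\le T)\dd v\le\Big(\frac Th+1\Big)\int\E\,\Phi(F,v)\dd v\\
&\qquad\lesssim k^\kappa\Big(k^{-d}+\int_{|v|>2/k}(k|v|)^{-2d}\dd v+\int_{|v|\ge k/3}|v|^{-2d}\dd v\Big)\lesssim k^{\kappa-d}.
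\end{align*}
The paths that leave $\overline U_k$ during $[0,T]$ form an open set, and $\overline U_k\subset U_{k+1}$. Hence $q_T(z)\le\liminf_{\eps\to0}\mP_z^\eps(\tau_k\le T)$. Apply Fatou's lemma and let $k\to\infty$. This gives $\int\E q_T(x,v)\dd v=0$ for every $x$. So almost surely $q_T=0$ Lebesgue almost everywhere, for all integers $T$. Fix such an $F$.

\emph{Step 4: every starting point.} Let $z\in U_k$. By the Markov property,
$$q_T(z)\le\mP_z^{(k)}(\tau_k\le t)+\int\one_{\{t<\tau_k\}}q_T(Z_t)\dd\mP_z^{(k)}.$$
By \eqref{kry} and \eqref{basic}, the measure $\int_0^1\mP^{(k)}_z(Z_t\in\cdot)\dd t$ is absolutely continuous. So the last term vanishes for almost every $t\in(0,1)$. Letting $t\to0$ along such times gives $q_T(z)=0$.

\emph{Step 5: conclusion.} Since $q_T(z)=0$ for all $T$, the consistent laws $\mP_z^{(k)}$ extend to a unique law $\mP_z$ that agrees with $\mP^{(k)}_z$ up to $\tau_k$ \cite[Theorem 1.3.5]{SV}. Under it $\tau_k\to\infty$, so $V$ never vanishes. By localization, Theorem \ref{det}\,(i) and (ii) show that $(\mP_z)$ is strong Markov and that $\mP_z$ is the law of an admissible weak solution. By Theorem \ref{det}\,(iii), the law of any admissible solution agrees with $\mP_z$ up to every $\tau_k$, and so equals $\mP_z$.

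Finally, $\mP_z^\eps$ agrees up to $\tau_k$ with the law with drift $\chi_kF_\eps$, and $\{\tau_k\le T\}$ is closed. For a continuous functional $\Psi$ of the path on $[0,T]$ with $|\Psi|\le1$, this gives
$$\limsup_{\eps\to0}\Big|\int\Psi\dd\mP_z^\eps-\int\Psi\dd\mP_z\Big|\le4\,\mP_z^{(k)}(\tau_k\le T).$$
The right side tends to zero as $k\to\infty$.
\end{proof}

\section{The Landau limit and sharpness}\label{s6}

We keep the notation of Section \ref{layers}. We assume $d\ge2$, $s\ge1/2$, $\eps\to0$, $\theta^2\Lambda_\eps\to1$ and $\nu\to\nu_0$. Then $a_j^2$ is of order $1/n$ if $s=1/2$, and of order $2^{-(2s-1)(n-j)}$ if $s>1/2$. With $J=\lceil40\log_2n\rceil$ this gives
\begin{equation}\label{sizes}
\sum_{j\le n}a_j^2\lesssim1,\qquad m_j\lesssim\sqrt n,\qquad\sum_{j\le2J}m_j\to0,\qquad\|O_j(t)\|_p\lesssim n^{3/2}\ell_j^{1/2}.
\end{equation}
The last bound comes from Lemma \ref{moment}. For $j>J$, its loss of a power of $n$ will be absorbed by a power of $\ell_j$.

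\subsection{The contribution of one scale}

For $j\ge1$ let $D_j(w)=\int_0^\infty C_j(rw)\dd r$. On $\{|w|\ge1/(2K)\}$, this symmetric matrix and its first two derivatives are $O(a_j^2)$.

\begin{lemma}\label{second}
Let $t_j\le t\le K$ and $u=t-t_j$. Let $\psi$ be $\sF_u$-measurable, with $C^2$ norm at most one on $\{|w|\le K\}$. Then
$$\big|\E\big[\one_{\{t<\sigma\}}\big(G_j(X_t)\cdot\psi(V_t)-\dv(D_j\psi)(V_t)\big)\big]\big|\lesssim e_j(t),$$
where $e_j(t)=n^4\big(\ell_j^{1/8}+\ell_j^{-1/2}(\E N_j(t))^{3/4}\big)$. Moreover, $\sum_{j>J}\int_{t_j}^Ke_j(t)\dd t\lesssim1/n$.
\end{lemma}

\begin{proof}
The last statement follows from $\int\E N_j\dd t\le t_j$, Jensen's inequality and $\ell_J\le n^{-40}$. Write $O=O_j(t)$ and $N=N_j(t)$, and call a quantity negligible if it is at most $Ce_j(t)$ in absolute value.

\emph{Step 1: Taylor expansion.} Define the vectors
$$\Theta_1=\one_\cE\,t_j\nabla\big(G_j(\cdot)\cdot\psi(V_u)\big)(y_t),\qquad\Theta_2=\one_\cE\,\nabla\big(G_j(y_t)\cdot\psi(\cdot)\big)(V_u).$$
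They are bounded by $C\ell_j^{-1/2}M_j$. By Lemma \ref{fresh} they have conditional mean zero given $\sF_u^j$. For a path $g$ on $[u,t]$ put
$$L(g)=\Theta_1\cdot\frac1{t_j}\int_u^tg_r\dd r+\Theta_2\cdot g_t.$$
Taylor's formula and \eqref{line} give
$$\big|\one_{\{t<\sigma\}}G_j(X_t)\cdot\psi(V_t)-\one_\cE G_j(y_t)\cdot\psi(V_u)-L(\bV-\bV_u)\big|\lesssim\ell_j^{-1/2}M_j(O^2+N).$$
The mean of the right side is negligible by \eqref{sizes} and H\"older's inequality. The second term on the left has mean zero. On $\cE$,
$$\bV_r-\bV_u=\sqrt{2\nu}(W_{r\wedge\sigma}-W_u)+\sum_{i=0}^ng^i_r,\qquad g_r^i=\int_u^r\one_{\{w<\sigma\}}G_i(X_w)\dd w.$$
The stopped Brownian increment differs from $W_r-W_u$ only if $N=1$, and $\E L(W-W_u)=0$. So its contribution is negligible.

\emph{Step 2: scales with $\ell_i<\ell_j^{5/4}$.} Here $i\ne j$, so each $\Theta\in\{\Theta_1,\Theta_2\}$ is $\sF_u^i$-measurable. For $w\ge u+t_i$ apply Lemma \ref{first} to the scale $i$ and the constant function $\Theta$. For smaller $w$ use $|G_i|\le\ell_i^{-1/2}M_i$. For $r\le t$ we obtain
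$$|\E[\Theta\cdot g_r^i]|\lesssim\ell_j^{-1/2}\big(n\,\ell_i^{1/2}+n^{5/2}\ell_j\big)\lesssim n^{5/2}\ell_j^{1/8}.$$
The sum of $\E L(g^i)$ over these $i$ is therefore negligible.

\emph{Step 3: scales with $\ell_i\ge\ell_j^{5/4}$.} Replace $g^i$ by $\tilde g_r^i=\int_u^rG_i(y_w)\dd w$. By \eqref{line},
\begin{align*}
|L(g^i-\tilde g^i)|&\lesssim\ell_j^{-1/2}M_jM_i\big(\ell_j^2\ell_i^{-3/2}O+\ell_j\ell_i^{-1/2}N\big)\\
&\lesssim\ell_j^{-1/2}M_jM_i\big(\ell_j^{1/8}O+N\big).
\end{align*}
The sum of these errors has negligible mean. If $i\ne j$, the path $\tilde g^i$ is $\sF_u^j$-measurable, so $\E L(\tilde g^i)=0$. For $i=j$, Lemma \ref{fresh} gives
\begin{align*}
\E[L(\tilde g^j)\mid\sF_u^j]&=\one_\cE\sum_{a,b}\int_0^{t_j}\Big(\psi^a(V_u)\,r\,\partial_bC_j^{ab}(rV_u)+\partial_b\psi^a(V_u)\,C_j^{ab}(rV_u)\Big)\dd r\\
&=\one_\cE\dv(D_j\psi)(V_u).
\end{align*}
The integral extends to infinity because $t_j|V_u|\ge5\ell_j$. By \eqref{line}, the last expression differs from $\one_{\{t<\sigma\}}\dv(D_j\psi)(V_t)$ by at most $C(O+N)$, whose mean is negligible.
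\end{proof}

\subsection{The limiting martingale problem}

\begin{proposition}\label{mart}
We have
$$\E\Big[\varphi(\bV_{\tau+h})-\varphi(\bV_\tau)-\int_\tau^{\tau+h}\one_{\{t<\sigma\}}\cL\varphi(V_t)\dd t\Big]\to0.$$
The convergence is uniform over $h>0$, bounded $(\sF_t)$-stopping times $\tau$, and $\sF_\tau$-measurable $\varphi$ with $C^3$ norm at most one on $\{|w|\le K\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the scales $j\le J$.} Put
$$\omega(h)^2=\sup_{h'\le h}\int_0^K\E|\bV_{r+h'}-\bV_r|^2\dd r,\qquad H=\sup_{h\ge\ell_J}\frac{\omega(h)}{\sqrt h}<\infty.$$
For $\psi$ with bounded $C^1$ norm, the right side in Lemma \ref{first} is at most a multiple of $e_j'(t)=\ell_j^{-1/2}\E[M_j(O_j(t)+N_j(t))]$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{coarse}
\int_{\{t_j\le t\le K\}}e_j'(t)\dd t\lesssim m_j\big(\ell_j^{-1/2}\omega(t_j)+1\big)\lesssim m_j(H+1),\qquad j\le J.
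\end{equation}

We claim that $H\lesssim1$. For $h\ge\ell_J$ and $h'\le h$, It\^o's formula gives
$$\E|\bV_{r+h'}-\bV_r|^2\le2\nu dh+2\sum_j\int_r^{r+h'}\E[\one_{\{t<\sigma\}}G_j(X_t)\cdot(V_t-\bV_r)]\dd t.$$
Integrate over $r\in[0,K]$. The times $t\le r+t_j$ contribute at most a multiple of
$$\omega(h)\sum_jm_j(\ell_j\wedge h)^{1/2}\lesssim\omega(h)\Big(\sqrt h\sum_{j\le2J}m_j+\sqrt n\,\ell_J\Big)\lesssim Hh.$$
For $t>r+t_j$ the expectation is $O(e'_j(t))$ if $j\le J$. By Lemma \ref{second} it is $O(a_j^2+e_j(t))$ if $j>J$. By Fubini's theorem, \eqref{sizes} and \eqref{coarse}, these times contribute at most $Ch(H+1)$. Hence $H^2\lesssim H+1$, which proves the claim. In particular, the sum of \eqref{coarse} over $j\le J$ tends to zero.

\emph{Step 2: the scales $j>J$.} Since $C_j$ is even, Fourier inversion gives $D_j(w)=\pi|w|^{-1}\int_{w^\perp}S_j(\xi)\dd\xi$. In polar coordinates, \eqref{D} then yields
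$$\sum_{j>J}D_j=\beta_\eps D,\qquad\beta_\eps=\theta^2\int_0^\infty r^{2s-2}\,\Xi(\ell_{J+1}r)\,\hat\rho(\eps r)^2\dd r,$$
where $\Xi(r)=\int_0^r\ell^{\gamma+1}\hat\phi(\ell)^2\dd\ell$. This function increases to one and is $O(r^2)$ at zero. The range $r\le2^{2J}$ contributes $o(1)$ to both $\beta_\eps$ and $\theta^2\Lambda_\eps$. Beyond it, $\Xi(\ell_{J+1}r)\to1$ uniformly. So $\beta_\eps\to1$.

\emph{Step 3: conclusion.} Apply It\^o's formula to $\varphi(\bV)$ on $[\tau,\tau+h]$. For the scale $j$, the times $t<\tau+t_j$ contribute $O(m_j\ell_j^{1/2})$. They contribute $O(a_j^2\ell_j)$ to the integral of $\dv(D_j\nabla\varphi)$. By \eqref{sizes}, both bounds sum to $o(1)$.

For the other times, $\psi=\one_{\{\tau+t_j\le t\le\tau+h\}}\nabla\varphi$ is $\sF_{t-t_j}$-measurable. By Lemma \ref{first} and Step 1, the scales $j\le J$ contribute $o(1)$. By Lemma \ref{second} and Step 2, the scales $j>J$ contribute
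$$\E\int_\tau^{\tau+h}\one_{\{t<\sigma\}}\dv(D\nabla\varphi)(V_t)\dd t+o(1).$$
The It\^o correction supplies the term $\nu_0\Delta\varphi$.
\end{proof}

Taking $\varphi$ proportional to $|\cdot-\bV_\tau|^2$ gives $\E|\bV_{\tau+h}-\bV_\tau|^2\le Ch+o(1)$. By Aldous's criterion \cite{Ald}, the continuous processes $\bV$ are tight in $C(\R_+;\R^d)$. Let $(V^*,\sigma^*)$ be any limit point in law of $(\bV,\sigma)$. Proposition \ref{mart} with deterministic $\tau$ shows that, for smooth $\varphi$,
\begin{equation}\label{limit}
\varphi(V_t^*)-\int_0^{t\wedge\sigma^*}\cL\varphi(V_r^*)\dd r
\end{equation}
is a martingale for the filtration generated by $(V^*_t,t\wedge\sigma^*)$. By lower semicontinuity, $\sigma^*\ge\sigma_K(V^*)$.

\subsection{Proofs of the remaining theorems}

\begin{proof}[Proof of Theorem \ref{landau}]
The matrix $\nu_0I+D$ has a smooth square root on $\R^d\setminus\{0\}$. So $\cL$ generates a unique diffusion $V^\infty$ from $v$, up to its exit from this set. By \eqref{limit}, $V^*$ and $V^\infty$ have the same law when each is stopped at its own time $\sigma_K$. In particular,
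$$\limsup_{\eps\to0}\bP(\sigma\le T)\le\bP(\sigma_K(V^\infty)\le T).$$
The first assertion follows once we know that $\sigma_K(V^\infty)\to\infty$ almost surely as $K\to\infty$.

If $\nu_0=c_2=0$, the speed $|V^\infty|$ is constant. Otherwise it is a diffusion with generator $r^{1-d}\partial_r(r^{d-1}a(r)\partial_r)$, where $a(r)=\nu_0+\pi|\mathbb S^{d-2}|c_2/r$. Its scale density $r^{1-d}/a(r)$ is not integrable at zero, because $d\ge3$. So the speed never vanishes. It does not explode, since the coefficients are bounded for $r\ge1$.

It remains to show that $X^\infty=\int_0^\cdot V^\infty_r\dd r$ has no self-intersection. The operator $\cL$ is elliptic on the state space of $V^\infty$, which is a sphere or $\R^d\setminus\{0\}$. In both cases $v\cdot\nabla_x+\cL$ satisfies the parabolic H\"ormander condition. So $(X_t^\infty,V^\infty_t)$ has a transition density that is locally bounded in $t>0$ and in the endpoint \cite{Hor}.

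Fix rationals $q<q'<q''$ and $R>1$, and condition on the path up to time $q$. The $R\delta$-neighborhood of the Lipschitz curve $X^\infty[0,q]$ has volume $O(\delta^{d-1})$. Suppose that $1/R\le|V^\infty|\le R$ on $[q',q'']$ and that $X^\infty$ meets this curve during $[q',q'']$. Then $X^\infty$ lies in the neighborhood at one of $O(1/\delta)$ grid times. This has probability $O(\delta^{d-2})$, which tends to zero with $\delta$. Hence $X^\infty$ is injective. So $\underline V^\infty$ is positive and continuous, and $\sigma_K(V^\infty)\to\infty$.

For the second assertion let $\theta=\nu=1$, $1/2\le s<1$ and $h=1/\Lambda_\eps$. By self-similarity, $(X_{ht}/h,V_{ht})$ has the annealed law of the solution of \eqref{reg} with parameters
\begin{equation}\label{resc}
\eps'=\eps/h,\qquad\theta'=h^{1-s},\qquad\nu'=h.
\end{equation}
The asymptotics of $\Lambda_\eps$ give $\eps'\to0$, $\theta'^2\Lambda_{\eps'}\to1$ and $\nu'\to0$. So the first assertion applies.
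\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,(ii)]
The argument works for all $d\ge2$. By stationarity we take $x=0$. It is enough to find $h_\eps\to0$ such that
\begin{equation}\label{move}
\lim_{\delta\to0}\limsup_{\eps\to0}\E\,\mP_z^\eps\Big(\sup_{t\le h_\eps}|V_t-v|\le\delta\Big)=0.
\end{equation}
Indeed, if $(\mP_z^{\eps_i})$ is tight on some time interval, the probability in \eqref{move} tends to one along $\eps_i$, for every $\delta$. By Fatou's lemma and \eqref{move}, this happens only for a null set of $F$.

For $s<1$ take $h_\eps=1/\Lambda_\eps$ and rescale as in \eqref{resc}. Fix $K>2\max(|v|,1/|v|)$. For $\delta<|v|/2$ the event in \eqref{move} implies $\sigma\ge1$ for the rescaled process. If \eqref{move} failed, some limit point $(V^*,\sigma^*)$ would satisfy $\sigma^*\ge1$ and $V^*\equiv v$ on $[0,1]$ with positive probability. But by \eqref{limit}, on this event $V^*$ has quadratic variation $2\operatorname{tr}D(v)>0$ at time one. This is a contradiction.

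For $s\ge1$ take $h_\eps=\eps^s$. Then $(X_{h_\eps t}/\eps,V_{h_\eps t})$ has the annealed law of the solution of
$$\mathrm dX'_t=\eps^{s-1}V'_t\dd t,\qquad\mathrm dV'_t=F_1(X'_t)\dd t+\sqrt{2\eps^s}\dd W_t.$$
As $\eps\to0$, $V'$ converges almost surely, uniformly on $[0,1]$, to a $C^1$ path with initial derivative $F_1(0)$. Since $F_1(0)\ne0$ almost surely, \eqref{move} follows.
\end{proof}

\end{document}
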